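# Drinfeld's conjecture on the stacks $\mathrm{BT}_n^{G,\mu}$ and sheared Witt vectors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Drinfeld's conjectural description of the stack of $n$-truncated Barsotti–Tate groups, and of its Shimurian analogues, in terms of sheared Witt vectors modulo $p^n$. The result holds in mixed characteristic for every prime $p$, every $n$ and every 1-bounded pair $(G,\mu)$. The comparison map is obtained by writing a morphism of ring stacks in terms of crossed-module presentations.

## 1. Introduction

Fix a prime $p$, an integer $n\ge1$, a finite field $k$ of characteristic $p$, and $\mathcal O=W(k)$. Let $G$ be a smooth affine group scheme over $\mathbb Z_p$. Let $\mu:\mathbb G_m\to G_{\mathcal O}$ be *1-bounded*, meaning that its weights on $\operatorname{Lie}G$ are at most 1. Our arguments use $(G,\mu)$ only modulo $p^n$.

Gardner and Madapusi [GM] define a stack $\mathrm{BT}_n^{G,\mu}$ by means of $G$-torsors on the syntomification. Drinfeld proposed a description that involves only Witt vectors. From the sheared Witt vectors ${}^sW$ he builds a ring stack ${}^s\mathcal R_n=\operatorname{Cone}(p^n:{}^sW\to{}^sW)$ and a graded ring stack ${}^s\mathcal R_n^\oplus$. He conjectured the following statement, for $\mathcal O=\mathbb Z_p$ ([Dr1, Conjecture D.8.4]; see also [Dr2, §1.2]).

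**Theorem A.** *There is a canonical isomorphism of stacks over $\operatorname{Spf}\mathcal O$, compatible with changing $n$:*
$$\mathrm{BT}_n^{G,\mu}\ \xrightarrow{\ \sim\ }\ \big[\,G({}^s\mathcal R_n)\,/\,G({}^s\mathcal R_n^\oplus)^{\mathbb G_m}\big].$$

For $G=\mathrm{GL}_h$, the left side is the stack of $n$-truncated Barsotti–Tate groups of height $h$ and of the dimension determined by $\mu$ [GM, Theorem A]. So Theorem A classifies these groups over all $p$-nilpotent rings in terms of sheared Witt vectors.

There is also a statement without sheafification. Let $Y^0(R)$ be the quotient groupoid formed directly from the ring ${}^sW(R)$, as in §2.3.

**Theorem B.** *Suppose the $\mathcal O$-algebra $R$ has a nilpotent ideal whose quotient is a semiperfect $k$-algebra. Then $Y^0(R)$ is a full subgroupoid of $\mathrm{BT}_n^{G,\mu}(R)$. It is the whole groupoid if $R$ is Artinian local with algebraically closed residue field.*

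### Previous results

* Gardner and Madapusi [GM] proved that $\mathrm{BT}_n^{G,\mu}$ is a smooth formal algebraic stack. We use this theorem.
* Ordinary Witt vector displays, due to Zink [Zi] and to Bültel–Pappas for general $G$, describe only a nilpotent locus. See [GM, §1].
* Lau [La] treated characteristic $p$. He proved that $\mathrm{BT}_n^{G,\mu}\otimes\mathbb F_p$ is a gerbe over the stack of truncated displays, and he introduced ${}^sW$ for semiperfect rings there. We claim no novelty for the special fibre of Theorem A.
* Hoff and Lau [HL] proved that $p$-divisible groups over $p$-nilpotent rings are equivalent to sheared displays. This corresponds to $G=\mathrm{GL}_h$ and $n=\infty$. They defer the truncated case, and record the general comparison as Drinfeld's conjecture.

What is new is the theorem in mixed characteristic, at every finite level and for every $(G,\mu)$, including $p=2$.

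### Method

Aldrovandi [Al], building on [AN], showed that ring stacks are presented by crossed bimodules, and that their morphisms are butterflies, that is, fractions of strict morphisms of presentations. We use this idea twice.

First, a point of the filtered prismatization of $R$ is a morphism of ring stacks $R\to W/M$. We present $R$ by the crossed module $\tilde V:F_*{}^sW(R)\to{}^sW(R)$ and write down such a morphism explicitly (§3). This produces the comparison map. No divided powers are needed, so $p=2$ requires no separate treatment.

Second, a change of presentation of ${}^s\mathcal R_n$ reduces the theorem, for two test rings, to a statement about ordinary groups (§5).

The general case then follows by deformation theory (§6). The unique lifting argument in §5 goes back to Zink and Lau. Hoff and Lau also use Frobenius thickenings and a Rim–Schlessinger condition in the way we do in §6.

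## 2. Definitions and quoted results

Rings are commutative, and test rings $R$ are $p$-nilpotent $\mathcal O$-algebras. Call $R$ *good* if $R_{\rm red}$ is perfect. An ideal is *nil* if all its elements are nilpotent. Stacks are taken for the fpqc topology, and $/\!/$ denotes a homotopy quotient without sheafification.

### 2.1. Presentations

A *crossed module* is an $E$-linear map $d:I\to E$ with $d(x)y=d(y)x$. This is the commutative form of a crossed bimodule, also called a quasi-ideal. The product $xy=d(x)y$ makes $I$ a nonunital ring. The nerve $E\oplus I^{\oplus\bullet}$ is a simplicial ring [Al, §2.1], and we write $[I\to E]$ for the resulting animated ring. We put
$$\bar E=E\otimes^L_{\mathbb Z}\mathbb Z/p^n=[E\xrightarrow{p^n}E].$$
We regard $\operatorname{Spf}E$ as a functor on $p$-nilpotent animated rings, so its reduction modulo $p^n$ is $\operatorname{Spec}\bar E$.

**Lemma 1.** *Let $E\to D$ be a smooth map of graded 1-truncated animated rings. For a graded 1-truncated $E$-algebra $E'$, let $Z(E')$ be the space of graded $E$-algebra maps $D\to E'$. Then $Z$ preserves limits and filtered colimits. If $\pi_0E'\to\pi_0E''$ is surjective with nil kernel, then $Z(E')\to Z(E'')$ is surjective on $\pi_0$.*

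*Proof.* Preservation of limits is formal. The cotangent complex $L_{D/E}$ is a summand of a finite graded free module, so lifting along graded square-zero extensions is unobstructed. In particular $\pi_0Z(E')=Z(\pi_0E')$, and $\pi_1Z(E')$ is the group of graded maps $\Omega_{\pi_0D/\pi_0E}\to\pi_1E'$. Both commute with filtered colimits, by finite presentation. Finally, a homogeneous nil ideal is a filtered union of homogeneous nilpotent ideals. ∎

### 2.2. Sheared Witt vectors

Let $\hat W\subset W$ be the ideal of Witt vectors whose components are nilpotent and almost all zero. Define sheaves
$$Q=W/\hat W,\qquad Q^{\rm perf}=\varprojlim\nolimits_FQ,\qquad A={}^sW=W\times_QQ^{\rm perf}.$$
We use the following facts from [Dr2, §§2–3], [HL, §2] and [BMV]. In them $R$ is good.

**(W1)** $A$ is a sheaf of $\delta$-algebras over $\mathcal O$. Its Frobenius $F$ is an epimorphism of sheaves. The ring $A(R)$ is derived $p$-complete, and $A(P)=W(P)$ for perfect $P$.

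**(W2)** There is an additive operator $\tilde V$ on $A$ with $x\tilde V(y)=\tilde V(F(x)y)$ and $F\tilde V=\tilde p$. Here $\tilde p=F(\xi)$ and $\xi=\tilde V(1)\equiv p \pmod{\hat W}$. In characteristic $p$ we have $\tilde V=V$ and $\xi=\tilde p=p$.

**(W3)** The sequences
$$0\to\hat W(R)\to A(R)\to Q^{\rm perf}(R)\to0,\qquad 0\to A(R)\xrightarrow{\tilde V^m}A(R)\to W_m(R)\to0$$
are exact. The ideal $\hat W(R)$ is a nil $\delta$-ideal, and $Q^{\rm perf}(R)$ is $p$-torsion-free.

**(W4)** For a nilpotent ideal $J\subset R$, the map $A(R)\to A(R/J)$ is surjective with kernel $\hat W(J)$.

Three consequences will be needed.

* The element $\xi$ is nilpotent modulo $p$, and $\delta(\xi)\equiv1-p^{p-1}\pmod{\hat W}$ is a unit.
* The surjection $A(R)/p\to R_{\rm red}$ has nil kernel, because $\tilde V(a)^2=\xi\tilde V(a^2)$.
* The torsion subgroup of $A(R)$ injects into $W(R)$.

### 2.3. Drinfeld's stack

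Define a graded ring $A^\oplus=\bigoplus_{j\in\mathbb Z}A_j$, with componentwise multiplication, by
$$A_j=\{(x,\ \tilde p^{-j}Fx):x\in A\}\quad(j\le0),\qquad A_j=\{(\tilde V(\tilde p^{\,j-1}y),\ y):y\in A\}\quad(j\ge1).$$
This is Drinfeld's ${}^sW^\oplus$. The two projections are ring maps $\tau,\sigma:A^\oplus\to A$. The map $\tau$ is bijective on $A_j$ for $j\le0$, and $\sigma$ is bijective on $A_j$ for $j\ge1$. We identify $A_0=A$ by $\tau$, so that $\sigma|_{A_0}=F$.

Put $t=(1,\tilde p)\in A_{-1}$ and $u=(\xi,1)\in A_1$. Then $tu=\xi$. For good $R$, (W3) gives the presentation
$$[A_1(R)\xrightarrow{t}A(R)]\ \xrightarrow{\ \sim\ }\ R.\tag{1}$$

Conjugation by $\mu$ grades the coordinate ring of $G_{\mathcal O}$. Let $\mathfrak m$ be its augmentation ideal. Signs are chosen so that 1-boundedness says that $\mathfrak m/\mathfrak m^2$ lies in degrees $\le1$.

For a graded animated $\mathcal O$-algebra $E$, let $H(E)=G(E)^{\mathbb G_m}$ be the group of graded maps from this coordinate ring to $E$. It is the automorphism group of the $G$-torsor $\mathcal P_\mu$ on $[\operatorname{Spec}E/\mathbb G_m]$ induced by $\mu$. Put
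$$Y^0(R)=G(\bar A(R))\,/\!/\,H(\bar A^\oplus(R)),\qquad h\cdot g=\tau(h)\,g\,\sigma(h)^{-1}.$$
Equivalently, $Y^0(R)$ classifies pairs $(\mathcal P,\theta)$, where $\mathcal P$ is a $G$-torsor on
$$\mathfrak X(R)=[\operatorname{Spec}\bar A^\oplus(R)/\mathbb G_m]$$
that is isomorphic to $\mathcal P_\mu$, and $\theta:\sigma^*\mathcal P\simeq\tau^*\mathcal P$.

The ring stacks ${}^s\mathcal R_n$ and ${}^s\mathcal R_n^\oplus$ are the sheafifications of $\bar A$ and $\bar A^\oplus$. The formulas for $\pi_0$ and $\pi_1$ in the proof of Lemma 1 show that $G$ and $H$ commute with sheafification. Hence the sheafification $Y$ of $Y^0$ is the right side of Theorem A.

### 2.4. The syntomification

We recall material from [Bh, §§5.3, 5.5, 6.1], [Dr3] and [GM].

**(S1)** A point of $R^\Delta$ over a $p$-nilpotent animated ring $S$ is a Cartier–Witt divisor $I\to W$ together with a map $R\to(W/I)(S)$. Multiplication by a Witt vector with nilpotent zeroth component and invertible first component is such a divisor.

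A point of $R^{\mathcal N}$ is a filtered Cartier–Witt divisor $d:M\to W$ together with a map $R\to(W/M)(S)$. Here $M$ is an extension of $F_*I$ by a line-bundle twist of $\mathbb G_a^\sharp=\ker F$, and the induced map $I\to W$ is a Cartier–Witt divisor. Restricting $d$ to the twist of $\mathbb G_a^\sharp$ defines $R^{\mathcal N}\to\mathbb A^1/\mathbb G_m$.

There are two open immersions $R^\Delta\to R^{\mathcal N}$. The map $j_{\rm HT}$ takes $M=I$. The map $j_{\rm dR}$ takes $M=W\times_{F_*W}F_*I$ and uses $W/M\simeq F_*(W/I)$. The stack $R^{\rm syn}$ is their coequalizer.

**(S2)** Let $R$ be a quasiregular semiperfect $k$-algebra. Put
$$C=A_{\rm cris}(R),\qquad N^j=\{c\in C:\varphi(c)\in p^jC\},\qquad C^\oplus=\bigoplus_{j\in\mathbb Z}N^jt^{-j},$$
where $N^j=C$ for $j\le 0$. Define $\tau,\sigma:C^\oplus\to C$ on $N^j$ by the inclusion and by $\varphi/p^j$.

The prism $(C,(p))$, with the map $R=C/N^1\to C/p$ induced by $\varphi$, gives an isomorphism $\operatorname{Spf}C\simeq R^\Delta$. There is a natural isomorphism $[\operatorname{Spf}C^\oplus/\mathbb G_m]\simeq R^{\mathcal N}$ over $\mathbb A^1/\mathbb G_m$, under which $j_{\rm dR}$ and $j_{\rm HT}$ are induced by $\tau$ and $\sigma$. The structure map $R^{\mathcal N}\to\operatorname{Spf}\mathcal O$ is the one given by $\mathcal O\to C$.

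**(S3)** Write $X=\mathrm{BT}_n^{G,\mu}$. By definition, $X(R)$ is the groupoid of $G$-torsors on $R^{\rm syn}\otimes\mathbb Z/p^n$ whose restriction to $R^{\mathcal N}\otimes\mathbb Z/p^n$ is, flat locally on $\operatorname{Spec}R$, the torsor induced by $\mu$ from the Breuil–Kisin twist. This twist differs from the tautological line bundle of $\mathbb A^1/\mathbb G_m$ by a line bundle pulled back from $\mathbb Z_p^\Delta$.

By [GM, Theorem D], *each $X\otimes\mathcal O/p^m$ is a smooth algebraic stack over $\mathcal O/p^m$ with affine diagonal.* In particular $X$ is an fpqc stack.

## 3. The comparison morphism

In this section $R$ is good, and we write $A$ for $A(R)$.

**Proposition 2.** *There are morphisms*
$$\iota:[\operatorname{Spf}A^\oplus/\mathbb G_m]\to R^{\mathcal N},\qquad \kappa:\operatorname{Spf}A\to R^\Delta,$$
*where $\iota$ is a morphism over $\mathbb A^1/\mathbb G_m$. The restrictions of $\iota$ along $\tau$ and $\sigma$ are identified with $j_{\rm dR}\kappa$ and $j_{\rm HT}\kappa$. All these data are natural in $R$.*

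*Proof.* Let $\lambda:A\to W(A)$ be the $\delta$-ring section of the projection. It satisfies $F\lambda=\lambda F=W(F)\lambda$. Write $\lambda(\xi)=[\xi]+V(\gamma)$. Then $\gamma_0=\delta(\xi)$ is a unit.

*Step 1: the divisor.* We use the standard family of [Dr3, §5]; compare also [LM, §1.1]. Over $\Lambda=\mathbb Z_{(p)}[t,u,\gamma_0^{\pm1},\gamma_1,\dots]$ put
$$M=\{(w,z)\in W\times F_*W:\ Fw=[u^p]z\},\qquad d(w,z)=[t]w+V(\gamma z).$$
This is a flat $W$-module scheme and an extension of $F_*W$ by $\mathbb G_a^\sharp$. The map $e:W\to M$, $e(w)=([u]w,Fw)$, satisfies
$$d\,e(w)=([tu]+V\gamma)\,w.\tag{2}$$
It is an isomorphism where $u$ is invertible. So $d$ satisfies the crossed-module identity there, and hence everywhere by flatness.

On $\mathbb G_a^\sharp$ the map $d$ is multiplication by $t$. On the quotient $F_*W$ it is multiplication by $[(tu)^p]+p\gamma$. Thus $d$ is a filtered Cartier–Witt divisor wherever $p$ and $tu$ are nilpotent.

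Give $t$, $u$ and the component $w_i$ the degrees $-1$, $1$ and $p^i$, and give $\gamma$ and $z$ degree 0. The construction is then $\mathbb G_m$-equivariant. Pulling back along $\Lambda\to A^\oplus$ gives a filtered Cartier–Witt divisor on $[\operatorname{Spf}A^\oplus/\mathbb G_m]$.

*Step 2: the map $R\to W/M$.* Let $y\in A_1$. Since $\sigma$ is bijective in positive degrees, there is a unique $w(y)\in W(A^\oplus)$ whose $i$-th component lies in $A_{p^i}$ for all $i$, and which satisfies $W(\sigma)(w(y))=\lambda(\sigma y)$. Put
$$\beta(y)=\big(w(y),\ \lambda(\sigma y)\big).$$
We claim that $\beta$ takes values in $M(A^\oplus)$, is additive, and satisfies
$$\beta(ay)=\lambda(a)\beta(y),\qquad d\beta(y)=\lambda(ty)\qquad(a\in A).$$

These are identities between Witt vectors of $A^\oplus$. As $A$ is a sheaf, they may be checked after a faithfully flat extension of $R$. By (W1) we may therefore assume that each element $y$ involved satisfies $\sigma y=Fb$ for some $b\in A$, that is, $y=bu$.

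The vector $[u]\lambda(b)$ has components of the required degrees, and its image under $W(\sigma)$ is $\lambda(Fb)$. Hence
$$\beta(bu)=e(\lambda(b)).$$
The claim now follows from the linearity of $e$ and from (2), because $[tu]+V\gamma=\lambda(\xi)$.

So $(\beta,\lambda)$ is a strict morphism of crossed modules. Together with (1) it gives a fraction
$$R\ \xleftarrow{\ \sim\ }\ [A_1\xrightarrow{t}A]\ \xrightarrow{(\beta,\lambda)}\ [M(A^\oplus)\xrightarrow{d}W(A^\oplus)].\tag{3}$$
This is the butterfly whose centre is the ring extension $(A\ltimes M(A^\oplus))/A_1$ of $R$.

By composition, (3) gives a map $R\to(W/M)(S)$ for every $p$-nilpotent animated $A^\oplus$-algebra $S$. The maps $\beta$ and $\lambda$ are $\mathbb G_m$-invariant by construction. This defines $\iota$.

*Step 3: gluing.* Define $\kappa$ by the Cartier–Witt divisor $\lambda(\tilde p):W\to W$ and the strict morphism
$$(\lambda\sigma,\ \lambda F):[A_1\to A]\longrightarrow[W(A)\xrightarrow{\lambda(\tilde p)}W(A)].\tag{4}$$

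Pull back along $\sigma$. Then $u=1$, so $(w,z)\mapsto w$ identifies $M$ with $W$. By (2), $d$ becomes multiplication by $\lambda(F\xi)=\lambda(\tilde p)$. The pair $(\beta,\lambda)$ becomes (4). This is $j_{\rm HT}\kappa$.

Pull back along $\tau$. Then $t=1$, so $(w,z)\mapsto(d(w,z),z)$ identifies $M$ with $\{(w',z):Fw'=\lambda(\tilde p)z\}$. The equivalence $W/M\simeq F_*(W/\lambda(\tilde p))$ is given by $z$ on $M$ and by $F$ on $W$. Its composite with $(\beta,\lambda)$ is again (4). This is $j_{\rm dR}\kappa$. ∎

**Lemma 3.** *For quasiregular semiperfect $R$, the data of Proposition 2 are induced by a natural graded ring map $f:C^\oplus\to A^\oplus$ commuting with $\tau$ and $\sigma$. For perfect $R$, the map $f$ is the identity of $W(R)[t,u]/(tu-p)$.*

*Proof.* By (S2) and the derived completeness of $A$, the map $\iota$ comes from a graded map $f$ with $f(t)=t$, and $\kappa$ comes from a map $g:C\to A$. Let $u=pt^{-1}\in C^\oplus$. Then $f(u)=u$, because $t$ is injective on $A_1$.

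The two identifications in Proposition 2 are given by units $\epsilon,\epsilon'\in A$ such that $\tau f=\epsilon^jg\tau$ and $\sigma f=\epsilon'^jg\sigma$ in degree $j$. Evaluating on $t$ and on $u$ gives $\epsilon=\epsilon'=1$. In particular $g$ is the degree zero part of $f$.

For perfect $R$, formula (4) is the point of $R^\Delta$ described in (S2). So $g$ is the identity, and hence so is $f$. ∎

For any good $R$, the map $\iota$ is a map over $\mathcal O$. Indeed, $\mathcal O$ is $p$-completely étale over $\mathbb Z_p$ and $A/p\to R_{\rm red}$ has nil kernel, so this follows from the perfect case.

By the same nilness, line bundles on $\operatorname{Spec}\bar A$ are trivial Zariski locally on $R$. The Cartier–Witt divisor underlying $M$ is $\lambda(\tilde p)$, which is defined over $A$. Hence the standard torsor of (S3) pulls back to $\mathcal P_\mu$, Zariski locally on $R$.

Let $X^0(R)\subset X(R)$ be the full subgroupoid of torsors whose pullback to $\mathfrak X(R)$ is isomorphic to $\mathcal P_\mu$. By (S3), every object of $X$ lies in $X^0$ fpqc locally. Proposition 2 gives a natural functor
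$$c_R:X^0(R)\longrightarrow Y^0(R).$$

## 4. Formal properties

A *thickening* is a surjection with nilpotent kernel.

**Lemma 4.** *Let $\mathcal F$ be $X^0$ or $Y^0$.*

1. *For a thickening $R'\to R$ of good rings, $\mathcal F(R')\to\mathcal F(R)$ is surjective on $\pi_0$.*
2. *If moreover $S\to R$ is any map of good rings, then $\mathcal F(S\times_RR')\simeq\mathcal F(S)\times_{\mathcal F(R)}\mathcal F(R')$.*
3. *$\mathcal F$ commutes with filtered colimits of good $k$-algebras.*

*Proof.* By (W4), $A^\oplus(R')\to A^\oplus(R)$ is surjective with nil kernel. Also by (W4), $A^\oplus$ takes the square in part 2 to a cartesian square. Since one leg is surjective, this square is homotopy cartesian, and it remains so after $\otimes^L\mathbb Z/p^n$.

In characteristic $p$ we have $p^n=V^nF^n$. Since $F$ is bijective on $Q^{\rm perf}$, (W3) gives an exact triangle
$$\operatorname{Cone}\big(F^n:\hat W(R)\to\hat W(R)\big)\to\bar A(R)\to W_n(R).$$
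The outer terms commute with filtered colimits. Hence so do $\bar A$ and $\bar A^\oplus$.

By Lemma 1, the functors $G(\bar A)$ and $H(\bar A^\oplus)$ have all three properties. So does $BH(\bar A^\oplus)$, because the classifying space functor preserves a pullback of groups when one leg is surjective on $\pi_0$. The fibration $G(\bar A)\to Y^0\to BH(\bar A^\oplus)$ now gives the lemma for $Y^0$.

The stack $X$ has properties 1 and 3 by smoothness. It has property 2 because algebraic stacks satisfy the strong Rim–Schlessinger condition [St].

Finally, apply Lemma 1 to the smooth affine morphism $\operatorname{Isom}(\mathcal P_\mu,\mathcal P)\to\mathfrak X(R)$. It shows that membership in $X^0$ can be tested modulo a nilpotent ideal. It also shows that an object which lies in $X^0$ over a filtered colimit of good $k$-algebras does so at some stage. Therefore $X^0$ inherits all three properties. ∎

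**Lemma 5.** *If $R$ is a semiperfect $k$-algebra and $R^\flat=\varprojlim_\varphi R$, then $X^0(R^\flat)\to X^0(R)$ is surjective on $\pi_0$.*

*Proof.* Write $R=R^\flat/I$ and $R_m=R^\flat/\varphi^m(I)$. Then $R^\flat=\varprojlim R_m$, and the transition maps have nil kernels.

Let $x\in X^0(R)$. A smooth algebraic stack with affine diagonal is left Kan extended from smooth algebras [EHKSY, Proposition A.0.4]. So $x$ comes from a smooth $k$-algebra mapping to $R$. This map lifts successively to all $R_m$. Thus $x$ lifts to some $\tilde x\in X(R^\flat)$.

It remains to show that $\tilde x\in X^0(R^\flat)$. Put $E(S)=W_n(S)[t,u]/(tu-p)$. Then
$$\bar A^\oplus(R^\flat)=E(R^\flat)=\varprojlim E(R_m)$$
in graded rings. The maps
$$\cdots\to E(R_1)\to E(R_0)\to E(R_{\rm red})=\bar A^\oplus(R_{\rm red})$$
are surjective with nil kernels. The torsor attached to $\tilde x$ is isomorphic to $\mathcal P_\mu$ over the last ring. By Lemma 1, an isomorphism lifts along the tower and passes to the limit. ∎

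## 5. Two test rings

**Proposition 6.** *Let $P$ be a perfect $k$-algebra. Then $c_R$ is an equivalence for $R=P$, and for $R=S_a:=P[x^{1/p^\infty}]/(x^a)$ with $a=1,2$.*

*Proof.* The case $R=P$ follows from Lemma 3. Let $R=S_a$, which is quasiregular semiperfect. Indices $i$ run through $\mathbb Z[1/p]_{\ge0}$ and are called *weights*. Put $h(i)=\lfloor i/a\rfloor$.

*Step 1: the ring $C^\oplus$.* The ring $C=A_{\rm cris}(R)$ is the $p$-completion of
$$D=\bigoplus_iW(P)e_i,\qquad e_i=[x^i]/h(i)!.$$
Legendre's formula gives
$$\varphi(e_i)\in\mathbb Z_p^\times\cdot p^{h(i)}e_{pi}.\tag{5}$$
So $N^j$ is the completion of $D_j=\bigoplus_iW(P)\,p^{\max(j-h(i),0)}e_i$. Put $D^\oplus=\bigoplus_jD_jt^{-j}$. Then $\bar D^\oplus=\bar C^\oplus$, and this is a discrete ring.

The part of $\bar D^\oplus$ of positive weight is a nil ideal. Indeed, it is generated by the elements $e_it^{-h(i)}$ with $i>0$. The $N$-th power of such an element is divisible by $h(Ni)!/(h(i)!)^N$, which tends to zero $p$-adically.

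*Step 2: the ring $A^\oplus$.* Let $B=W(P)\oplus\hat W(R)\subset A$. This subring is stable under $F$ and $V$, so it defines a graded subring $B^\oplus\subset A^\oplus$.

We have $B/VB=R=A/VA$, and $F$ is bijective on both $B/\hat W(R)$ and $A/\hat W(R)$. Thus $B\to A$ induces isomorphisms on the cones of $V$ and of $F$, and hence on the cone of $p=VF$. Therefore $\bar B\simeq\bar A$ and $\bar B^\oplus\simeq\bar A^\oplus$.

Every element of $\hat W(R)$ is uniquely a finite sum of homogeneous Witt vectors [BMV, §2.2]. Here a vector has weight $i$ if its $m$-th component lies in $Px^{p^mi}$ for all $m$. Since $V^m[bx^{p^mi}]=V^m([b])[x^i]$, we get
$$B=\bigoplus_{i<a}W(P)\cdot[x^i].\tag{6}$$

*Step 3: the map $f$.* Apply naturality in Lemma 3 to $P[x^{1/p^\infty}]\to R$. This shows that $f$ is $W(P)$-linear and that $f([x^i])=[x^i]$. For $i>0$ this element lies in $\hat W(R)\subset A$, since all its $p$-power roots $[x^{i/p^m}]$ vanish in $Q(R)$. In particular $f(e_i)=[x^i]$ for $i<a$.

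We claim that $f(e_i)=0$ for $i\ge a$. This element is torsion, since $h(i)!f(e_i)=[x^i]=0$. So it suffices to show that its image $w\in W(R)$ vanishes.

Consider the two $P$-algebra maps $\rho,\rho':R\to R[s^{1/p^\infty}]$ given by $x^i\mapsto s^ix^i$ and $x^i\mapsto x^i$. On $A_{\rm cris}$ they satisfy $\rho(e_i)=[s^i]\rho'(e_i)$. By naturality of $f$, the components of $w$ satisfy $\rho(w_m)=s^{p^mi}\rho'(w_m)$. Hence $w_m\in Px^{p^mi}=0$, which proves the claim.

Since $f$ commutes with $\tau$ and $\sigma$, it maps $D^\oplus$ into $B^\oplus$. This map is surjective. In degrees $\le0$ this follows from (6). In degree $j\ge1$, use that $\sigma(p^je_{i/p}t^{-j})=e_i$ for $i<a$.

Let $K^\oplus=\bigoplus_j K_j$ be the kernel of $D^\oplus\to B^\oplus$, and put $K=K_0$. By (5) and (6), $K^\oplus$ is graded by weight, and only positive weights occur. Moreover,
$$\tau:K_j\to K\ \text{ is bijective for all } j\le1.\tag{7}$$
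This is clear for $j\le0$. For $j=1$, note that $D_1\to D$ and $B_1\to B$ are injective, and that $f$ induces the identity on their common cokernel $R$.

Write $K_{\ge r}$ for the part of weight $\ge r$. Under (7), $\sigma$ becomes the endomorphism $\varphi/p^j$ of $K$. By (5), for $j\le1$,
$$(\varphi/p^j)(K_{\ge r})\subset K_{\ge pr},\qquad (\varphi/p^j)(K_{\ge(n+1)a})\subset p^nK.\tag{8}$$

*Step 4: change of presentation.* We have $B=[K\to D]$, and both $K$ and $D$ are $p$-torsion-free. Reducing this presentation modulo $p^n$ gives
$$\bar A\simeq[B\xrightarrow{p^n}B]\simeq[\bar K\to\bar D].$$
The second equivalence is the butterfly with centre $D/p^nK$. In the same way $\bar A^\oplus\simeq[\bar K^\oplus\to\bar D^\oplus]$, compatibly with $\tau$ and $\sigma$.

By Step 1, the surjection $\bar D^\oplus\to\pi_0\bar A^\oplus$ has nil kernel, and the nonunital ring $\bar K^\oplus$ is nil. By Lemma 1, a torsor on $R^{\mathcal N}\otimes\mathbb Z/p^n$ is isomorphic to $\mathcal P_\mu$ if and only if its pullback to $\mathfrak X(R)$ is. So (S2) and Lemma 3 identify $c_R$ with
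$$G(\bar D)/\!/H(\bar D^\oplus)\longrightarrow G(\bar A)/\!/H(\bar A^\oplus).\tag{9}$$

The maps $G(\bar D)\to G(\bar A)$ and $H(\bar D^\oplus)\to H(\bar A^\oplus)$ are surjective on $\pi_0$, by Lemma 1. In particular (9) is essentially surjective. The homotopy fibre product $\bar D\times_{\bar A}\bar D$ is $\bar D\ltimes\bar K$, and similarly in the graded case. Hence the homotopy kernels of these two maps are the discrete groups
$$G(\bar K)=\operatorname{Hom}(\mathfrak m,\bar K),\qquad H(\bar K^\oplus)=\operatorname{Hom}_{\rm gr}(\mathfrak m,\bar K^\oplus),$$
where $\operatorname{Hom}$ denotes maps of nonunital $\mathcal O$-algebras.

The fibre of (9) over the image of $g\in G(\bar D)$ is therefore $G(\bar K)/\!/H(\bar K^\oplus)$, for the action
$$h*v=\tau(h)\,v\,\big(g\sigma(h)g^{-1}\big)^{-1}.$$
It remains to prove that this action is simply transitive.

*Step 5: unique lifting.* Choose homogeneous $z_1,\dots,z_q\in\mathfrak m$ lifting a basis of $\mathfrak m/\mathfrak m^2$. Their degrees $j_l$ are at most 1. A map from $\mathfrak m$ to a nil algebra kills a power of $\mathfrak m$. Since $G$ is smooth, evaluation at the $z_l$ therefore gives bijections of sets
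$$G(\bar K)=\bar K^q,\qquad H(\bar K^\oplus)=\prod_l\bar K_{j_l}.$$
By (7), $\tau:H(\bar K^\oplus)\to G(\bar K)$ is an isomorphism. Define an endomorphism of the group $G(\bar K)$ by
$$U(v)=g\,\sigma(\tau^{-1}v)\,g^{-1}.$$

Conjugation by $g$ preserves $G(\bar K_{\ge r})$, because $\bar K_{\ge r}$ is a $\bar D$-submodule. So by (8), $U$ maps $G(\bar K_{\ge r})$ into $G(\bar K_{\ge pr})$, and it kills $G(\bar K_{\ge(n+1)a})$. Each $v$ lies in $G(\bar K_{\ge r})$ for some $r>0$, since its coordinates involve finitely many weights, all positive. Hence $U^N(v)=1$ for large $N$.

The orbit map of $1$ is identified with $v\mapsto vU(v)^{-1}$. It is surjective, because the finite product $b\,U(b)\,U^2(b)\cdots$ maps to $b$. It is injective, because if $v$ and $v'$ have the same image, then $v'^{-1}v$ is fixed by $U$ and so equals 1. Thus the action is simply transitive. ∎

## 6. Proof of the theorems

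Let $R$ be good, let $x\in X^0(R)$, and let $J$ be an $R$-module. Write $R\oplus J$ for the trivial square-zero extension. Let $T_x(J)$ be the fibre of $X^0(R\oplus J)\to X^0(R)$ over $x$, and let $T'_x(J)$ be the corresponding fibre for $Y^0$ over $c(x)$. We say that $(x,J)$ is *matched* if $c:T_x(J)\to T'_x(J)$ is an equivalence. Lemma 4 has two consequences.

**(a)** *If $x$ is the image of $x_S\in X^0(S)$ under a map $S\to R$ of good rings, then $(x,J)$ is matched if and only if $(x_S,J)$ is.* This holds because $S\oplus J=S\times_R(R\oplus J)$.

**(b)** *Let $R'\to R$ be a square-zero extension with kernel $J$. The square*
$$\begin{array}{ccc}X^0(R')&\to&Y^0(R')\\ \downarrow&&\downarrow\\ X^0(R)&\to&Y^0(R)\end{array}\tag{10}$$
*is cartesian if and only if $(x,J)$ is matched for all $x\in X^0(R)$.*

To see (b), lift $x$ to $x'\in X^0(R')$. We have $R'\times_RR'=R'\oplus J$. So Lemma 4(2) identifies the map between the vertical fibres over $x$ and $c(x)$ with $T_{x'}(J)\to T'_{x'}(J)$. Now apply (a).

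**Lemma 7.** *If $R$ is a semiperfect $k$-algebra, then every pair $(x,J)$ is matched.*

*Proof.* By Lemma 5 and (a), we may assume that $R=P$ is perfect.

By Proposition 6, the square (10) for $S_2\to S_1$ is cartesian. The kernel $J_0$ of $S_2\to S_1$ is a nonzero free $P$-module. By (a) and (b), $(x,J_0)$ is matched. As $P$ is a retract of $J_0$, the pair $(x,P)$ is matched. By Lemma 4, $T_x$ and $T'_x$ preserve finite products and filtered colimits. Hence $(x,J)$ is matched for every free module $J$.

Since $T_x$ and $T'_x$ are product-preserving functors on an additive category, they lift canonically to connective spectra. For an exact sequence $0\to J'\to J\to J''\to0$ we have
$$P\oplus J'=P\times_{P\oplus J''}(P\oplus J).$$
By parts 1 and 2 of Lemma 4, both functors take this sequence to a fibre sequence whose last map is surjective on $\pi_0$. This is a cofibre sequence of spectra.

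Let $L(J)$ be the cofibre of $T_x(J)\to T'_x(J)$. It is connective and vanishes on free modules. Taking $J$ free above gives $L(J'')\simeq L(J')[1]$. By induction, every value of $L$ is $m$-connective for all $m$. Hence $L=0$. ∎

**Proposition 8.** *If $R$ is a thickening of a semiperfect $k$-algebra, then $c_R$ is an equivalence.*

*Proof.* First let $R=P/(f_1,\dots,f_r)$ with $P$ perfect. Put
$$R_m=P/(f_1^{1/p^m},\dots,f_r^{1/p^m}).$$
Each map $R\to R_m$ is a finite composite of square-zero extensions of semiperfect rings. By Lemma 7 and (b),
$$X^0(R)\simeq Y^0(R)\times_{Y^0(R_m)}X^0(R_m).$$
Pass to the colimit over $m$, using Lemma 4(3). The ring $\varinjlim R_m$ is perfect, so $c$ is an equivalence over it. Hence $c_R$ is an equivalence.

Any semiperfect $k$-algebra $R$ is a filtered colimit of quotients of $R^\flat$ by finitely generated ideals. So $c_R$ is an equivalence in this case too.

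Finally, let $N\subset R$ be a nilpotent ideal such that $R/N$ is a semiperfect $k$-algebra. For $m\ge 1$, the kernel $J=N^m/N^{m+1}$ of $R/N^{m+1}\to R/N^m$ is an $R/N$-module. Apply (a) to $R/N^m\to R/N$ and use Lemma 7. This shows that $(x,J)$ is matched for every $x\in X^0(R/N^m)$. By (b) and induction on $m$, the functor $c_R$ is an equivalence. ∎

**Proof of Theorem A.** The $p$-nilpotent $\mathcal O$-algebras $R$ with $R/p$ semiperfect are closed under finite products and tensor products. They form a basis of the fpqc topology, as one sees by adjoining $p$-power roots. So restriction to them is an equivalence on truncated fpqc sheaves, and it commutes with sheafification.

On this basis, $c:X^0\to Y^0$ is an equivalence by Proposition 8. The sheafification of $X^0$ is $X$, because $X^0$ is a full subfunctor that contains every object locally. The sheafification of $Y^0$ is $Y$. Hence $X\simeq Y$.

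The isomorphisms are compatible with changing $n$, because the morphisms of Proposition 2 do not depend on $n$. ∎

**Proof of Theorem B.** The first assertion is Proposition 8. For the second, recall that membership in $X^0$ can be tested modulo a nilpotent ideal. So it suffices to show that $X^0(\Omega)=X(\Omega)$ for an algebraically closed field $\Omega$ over $k$.

An object $x\in X(\Omega)$ lies in $X^0(S)$ for some nonzero good $\Omega$-algebra $S$, and hence in $X^0(S_{\rm red})$. By Lemma 4(3), it lies in $X^0(S_0)$, where $S_0$ is the perfection of a nonzero finitely generated $\Omega$-algebra. Specializing at an $\Omega$-point of $S_0$ gives $x\in X^0(\Omega)$. ∎

## References

* [Al] E. Aldrovandi, *Stacks of Ann-categories and their morphisms*, arXiv preprint, January 2015.
* [AN] E. Aldrovandi, B. Noohi, *Butterflies I: morphisms of 2-group stacks*, Adv. Math. 221 (2009).
* [Bh] B. Bhatt, *Prismatic F-gauges*, lecture notes, Princeton, 2022.
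* [BMV] B. Bhatt, A. Mathew, V. Vologodsky, *Sheared Witt vectors*, arXiv:2607.01178.
* [Dr1] V. Drinfeld, *On the Lau group scheme*, arXiv:2307.06194.
* [Dr2] V. Drinfeld, *Ring stacks conjecturally related to the stacks $\mathrm{BT}_n^{G,\mu}$*, arXiv:2510.04958.
* [Dr3] V. Drinfeld, *Prismatization*, Selecta Math. 30 (2024).
* [EHKSY] E. Elmanto, M. Hoyois, A. Khan, V. Sosnilo, M. Yakerson, *Modules over algebraic cobordism*, Forum Math. Pi 8 (2020).
* [GM] Z. Gardner, K. Madapusi, *An algebraicity conjecture of Drinfeld and the moduli of $p$-divisible groups*, arXiv:2412.10226.
* [HL] M. Hoff, E. Lau, *Sheared displays and $p$-divisible groups*, arXiv:2601.12565.
* [La] E. Lau, *The Shimurian BT stack is a gerbe over truncated displays*, arXiv:2510.23207.
* [LM] D. Lahoti, D. Manam, *Cohomology theories in the moduli of ring stacks*, arXiv:2510.09582.
* [St] The Stacks Project, chapter *Artin's Axioms*, section *Strong Rim–Schlessinger*.
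* [Zi] T. Zink, *The display of a formal $p$-divisible group*, Astérisque 278 (2002).
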